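\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage,amssymb,amsmath}

\newcommand{\F}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathrm H}
\newcommand{\SG}{\mathfrak S}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\IO}{\mathrm{IO}_3}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\SF}[1]{\mathbb S_{#1}}
\newcommand{\dd}{\mathsf d}
\newcommand{\tpsi}{\tilde\psi}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}

\title{Assembling homology classes from graphs of rank three}
\author{Claude}
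\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conant, Hatcher, Kassabov and Vogtmann computed the rational cohomology of the groups $\Gamma_{n,s}$ as $\SG_s$-modules for $n\le2$. We do this for $n=3$, in all degrees and for all $s$, in terms of cusp forms for $\SL_2(\Z)$ and $\SL_3(\Z)$. It follows that every Eisenstein class in the homology of $\Aut(F_n)$ is zero. On the other hand, by gluing up the leaves of a single graph of rank three we show that for odd $n$ the cusp forms of weight $n-1$ embed in $H^{2n-3}(\Out(F_n);\C)$. Thus the Betti number of $\Out(F_n)$ in its virtual cohomological dimension is unbounded, contrary to a conjecture of Church, Farb and Putman.
\end{abstract}

\maketitle

\section*{Introduction}

This paper determines the cohomology of the groups $\Gamma_{3,s}$ and applies the result to the unstable homology of $\Aut(F_n)$ and $\Out(F_n)$. Unless other coefficients are shown, homology and cohomology are taken in a field $\F$ of characteristic zero.

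We begin with what is known. The group $\Gamma_{n,s}$ consists of the homotopy classes of self-equivalences of a graph $X_{n,s}$ of rank $n$ that fix its $s$ leaves. Gluing graphs along leaves gives \emph{assembly maps} between the homology groups of the $\Gamma_{n,s}$. Conant, Hatcher, Kassabov and Vogtmann \cite{CHKV} computed $H^*(\Gamma_{n,s})$ for $n\le 2$ and assembled from it many candidates for nonzero classes in $\Gamma_{n,0}=\Out(F_n)$ and $\Gamma_{n,1}=\Aut(F_n)$. Among them are the Morita classes and the Eisenstein classes $\mathcal E_k\in H_{4k+3}(\Aut(F_{2k+3}))$. Kupers, Miller and Patzt \cite{KMP} have recently proved that the Morita classes are nonzero. Grego, V\'itek and Willwacher \cite{GVW} have shown by computer that $\mathcal E_1$ and $\mathcal E_2$ vanish, contrary to earlier reports. Their tables also show that the top group $H^{2n-3}(\Out(F_n))$ has dimension $1,3,24$ for $n=7,8,9$, the first value being due to Bartholdi. To our knowledge these are the only ranks in which this group was known to be nonzero.

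In rank three, apart from computer calculations for small $s$, the closest result is that of Conant \cite{Conant}. For even $s$ he identified the top group $H^{s+3}(\Gamma_{3,s})$ with a cohomology group of $\GL_3(\Z)$. He asked for a conceptual proof of this, and for an explanation of the classes that appear when $s$ is odd.

Our main result, Theorem~\ref{thm:main}, covers all degrees and both parities. It says that
$$
H^i(\Gamma_{3,s})\cong\bigoplus_{\lambda}\big(P_{\lambda'}\circ P_{(s-|\lambda|)}\big)^{\oplus h^{i-|\lambda|}(\lambda)},
\qquad h^p(\lambda)=\dim H^p\big(\Out(F_3);\SF\lambda H^1(F_3)\big),
$$
and it evaluates the numbers $h^p(\lambda)$. For $|\lambda|$ even they agree in every degree with those of $\GL_3(\Z)$. For $|\lambda|$ odd they are concentrated in degree $3$, where we give a closed formula, with three exceptions up to adding multiples of $(2,2,2)$:
$$h^1(3,1,1)=h^2(5,2,0)=h^2(6,2,1)=1.$$
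One ingredient of the answer is not in closed form. When $|\lambda|$ is even and $\lambda_1-\lambda_2=\lambda_2-\lambda_3$ the answer includes the dimension of a space of cusp forms for $\SL_3(\Z)$, for which we know no formula.

Section~\ref{sec:groups} constructs a small chain complex for the kernel $\IO$ of $\Out(F_3)\to\GL_3(\Z)$. In Section~\ref{sec:H2} we show that $H_2(\IO)$, which is infinite-dimensional by Bestvina, Bux and Margalit \cite{BBM}, is spanned by one orbit of classes with large stabilizers. In Section~\ref{sec:coh} this reduces the computation to a difference equation for a polynomial in two variables. Related earlier work on these groups includes Baker's study of the Jacobian map on Outer space \cite{Baker} and Satoh's calculations in the second cohomology of $\mathrm{IA}_3$ \cite{Satoh}.

Section~\ref{sec:glue} has two applications. First, every odd-dimensional class of $\Aut(F_n)$ or $\Out(F_n)$ assembled from a graph of rank two and a graph of rank one is zero (Theorem~\ref{thm:vanish}). This includes all the $\mathcal E_k$. Second, writing $\mathcal S_k$ for the space of cusp forms of weight $k$ for $\SL_2(\Z)$, we have
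$$\dim H^{2n-3}\big(\Out(F_n)\big)\ \ge\ \dim\mathcal S_{n-1}\qquad\text{for all odd }n\ge3$$
(Theorem~\ref{thm:vcd}). This disproves \cite[Conjecture 12]{CFP}. These classes are detected in $\GL_n(\Z)$. We understand that strategy to originate in \cite{KMP} and claim no credit for it.

\section{The groups $\Gamma_{3,s}$ and $\IO$}\label{sec:groups}

\subsection{Definitions}
We use the notation of \cite{CHKV}. Thus $P_\lambda$ is the irreducible representation of a symmetric group attached to a partition $\lambda$, $\lambda'$ is the transpose, $\SF\lambda$ is the Schur functor, and $P\circ P'$ is induced from $P\otimes P'$. From \cite{CHKV} we take the extensions
$$1\to F_n^{\,k}\to\Gamma_{n,s}\to\Gamma_{n,s-k}\to1\qquad(k<s,\text{ or }k=s\text{ and }n\ge2)$$
and the decomposition
\begin{equation}\label{eq:fibre}
H^q(F_n^{\,s})=\bigoplus_{|\lambda|=q}\SF\lambda H^1(F_n)\otimes\big(P_{\lambda'}\circ P_{(s-q)}\big).
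\end{equation}

Put $L=H^1(F_3;\Z)$ and $\h=L\otimes\F$. Fix an orientation of $L$, and identify $\GL_3(\Z)$ with $\GL(L)=\SL_3(\Z)\times\{\pm I\}$. A module is \emph{even} or \emph{odd} if $\iota=-I$ acts on it by $1$ or $-1$. A basis $(x,y,z)$ of $L$ has dual basis $(\xi,\eta,\zeta)$.

\subsection{Forested graphs}
Let $K$ be the spine of reduced Outer space in rank $3$. It is contractible, and $\Out(F_3)$ acts on it with finite stabilizers \cite{CV}. The group $\IO$ is torsion-free, so it acts freely. The cubes of $K/\IO$ are pairs consisting of a graph $G$ and a forest in $G$. Here $G$ has no separating edges, has all valences at least $3$, and is \emph{marked} by an isomorphism $H^1(G;\Z)\cong L$. The marking labels each oriented edge by a vector of $L$, and the labels entering a vertex sum to zero. For any $\GL_3(\Z)$-module $M$, the cohomology of $\Hom_{\GL_3(\Z)}(C_*(K/\IO),M)$ is $H^*(\Out(F_3);M)$.

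Write $[e_1,\dots,e_k]$ for a forest with ordered edges. The cellular boundary is $\partial-\dd$, where $\partial$ contracts and $\dd$ omits $e_i$ with the sign $(-1)^{i-1}$; see \cite{CVK}. For fixed $G$ the forests form the independence complex of a matroid, which is shellable. Hence the homology of $\dd$ is just the space $Z(G)$ of $\dd$-cycles made of spanning trees. It follows that $\mathcal L=\big(\bigoplus_GZ(G),\partial\big)$ is a quasi-isomorphic subcomplex of $C_*(K/\IO)$.

There are eight types of graph. Five are $3$-edge-connected:
\begin{itemize}
\item the rose $\mathsf R$, and the graph $\mathsf B$ with two vertices joined by four edges;
\item the graph $\Theta$, a theta graph with a loop at one vertex;
\item the complete graph $K_4$, and the graph $\mathsf D$ obtained by contracting one of its edges.
\end{itemize}
Each of the other three has a disconnecting pair of edges $e',e$:
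\begin{itemize}
\item $\mathsf C$ is the cycle formed by $e',e$, with a loop at each vertex. Here $Z(\mathsf C)$ has basis $\dd[e',e]$.
\item $\Theta'$ is a theta graph with one edge subdivided into $e',e$ and a loop at the new vertex. Here $Z(\Theta')$ has basis $\dd[e',e,f]$, with $f$ one of the two undivided edges.
\item $\mathsf N$ consists of two double edges $\{f,\bar f\}$ and $\{g,\bar g\}$ joined in a ring by $e',e$. Here $Z(\mathsf N)$ has as a basis the four cycles of the form $\dd[e',e,f,g]$.
\end{itemize}
In these three cases an involution of $G$ exchanges $e'$ and $e$, reverses the other edges, and induces $-I$. So $\iota$ acts on $Z(G)$ by $-1$. For $\mathsf R$ and $\mathsf B$, reversing all edges induces $-I$, so $\iota$ acts on $Z(G)$ by $1$. The marked graphs of types $\Theta,\mathsf D,K_4$ are permuted freely by $\iota$.

\subsection{The even part}
In degree $3$ and for polynomial representations, the following isomorphism is due to Conant \cite{Conant}.

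\begin{proposition}\label{prop:even}
The module $H_q(\IO)$ is odd for every $q>0$. Hence for even $M$ the map $H^*(\GL_3(\Z);M)\to H^*(\Out(F_3);M)$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $K'\subset K/\IO$ be the subcomplex of $3$-edge-connected graphs. Since $Z(G)$ is odd for the other graphs, the even part of $H_*(\IO)$ is $H_*(K'/\iota)$. Associate to $G$ the cone in $\Sym^2(L\otimes\R)$ spanned by the squares of its labels. By the classical Voronoi reduction of ternary forms, the cones of type $K_4$ and their faces triangulate the space of positive definite forms. The faces meeting this space are obtained by contracting forests, so they are the cones of the graphs in $K'$. For each of the five types the stabilizer of the cone is generated by $\Aut(G)$ and $\iota$; its order is $48,48,24,16,48$ for $\mathsf R,\mathsf B,\Theta,\mathsf D,K_4$. Thus the cone determines the marked graph up to $\iota$. So $K'/\iota$ is the complex dual to the Voronoi decomposition, and it is contractible. The second statement follows from the Hochschild--Serre spectral sequence, since odd modules have no $\GL_3(\Z)$-cohomology.
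\end{proof}

\subsection{The odd part}
Let $C_1$ be the vector space with a generator $\psi(z;x,y)$ for each basis of $L$, the generator being odd in $z$, even in $x$ and in $y$, and antisymmetric in $x,y$. Let $C_2$ have a generator $Q(\ell;x,y)$ for each basis $(\ell,x,y)$, with the relations
\begin{equation}\label{eq:Qrel}
\begin{gathered}
Q(-\ell;x,y)=Q(\ell;x,y)=-Q(\ell;-x,-y),\\
Q(\ell;x,y)+Q(\ell;x,z)=Q(\ell;y,x)+Q(\ell;z,x)\qquad(x+y+z=0).
\end{gathered}
\end{equation}
For a basis $(u,u',w)$ we always put $v=-u-w$, $v'=-u'-w$ and $t=u'-u$, and we define
\begin{equation}\label{eq:R}
\begin{split}
R(w;u,u')={}&Q(t;w,u)+Q(t;w,v)-Q(v';w,u)-Q(u';w,v)\\
&-Q(v;w,u')-Q(u;w,v')+Q(w;v,-t)+Q(w;u,t).
\end{split}
\end{equation}
Let $C_3$ be the odd part of the sum of the $Z(G)$ with $G$ of type $K_4$.

\begin{proposition}\label{prop:odd}
The odd part of $C_*(K/\IO)$ is equivariantly homotopy equivalent to a complex $C_3\to C_2\to C_1$ in which the image of $C_3$ is spanned by the $R(w;u,u')$ and
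\begin{equation}\label{eq:dQ}
\partial Q(\ell;x,y)=\psi(x;\ell,z)-\psi(x;\ell,y)-\psi(z;\ell,x)\qquad(x+y+z=0).
\end{equation}
\end{proposition}

\begin{proof}
All the modules involved are induced from finite subgroups and so are projective. It therefore suffices to find quasi-isomorphisms. We work in $\mathcal L/(1+\iota)\mathcal L$, where $\mathsf R$ and $\mathsf B$ disappear.

Take the graph $\mathsf C$ whose cycle is labeled $z$ and whose loops are labeled $x,y$. Let $\psi(z;x,y)$ be the edge entering the vertex carrying $x$ minus the edge leaving it. This identifies the part of type $\mathsf C$ with $C_1$.

Next take $\Theta'$ with loop $\ell$ and parallel edges $x,y,z$, where $x$ is divided into a first half $x^-$ and a second half $x^+$. Put $\phi(\ell;x,y)=\dd[x^-,x^+,y]$. Contracting $x^-$ and contracting $x^+$ give graphs exchanged by $\iota$, so
$$\partial\phi(\ell;x,y)=2\big([x]-[y]\big)_{\Theta'/x^-}+\psi(x;\ell,z).$$
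Fix $\ell$ and $\{x,y,z\}$. The first term maps the span of the six $\phi$'s onto the $2$-dimensional space $Z(\Theta)$. Its kernel contains the six elements
$$Q(\ell;x,y)=\phi(\ell;x,y)-\phi(\ell;x,z)-\phi(\ell;z,y).$$
Modulo these $\phi$ is antisymmetric and additive, so they span the $4$-dimensional kernel. They satisfy \eqref{eq:Qrel}, both sides of the second line being $-\phi(\ell;y,z)-\phi(\ell;z,y)$, and by counting dimensions there are no other relations. So the sum of the kernels is $C_2$, and \eqref{eq:dQ} holds.

Let $\mathsf D$ have single edge $e$ and double edges $\{f,\bar f\},\{g,\bar g\}$. It equals $\mathsf N/e'$ for a unique $\mathsf N$, and $\mathsf N/e=\iota\mathsf D$. Therefore
\begin{equation}\label{eq:N}
\partial\,\dd[e',e,f,g]=-2\,\dd[e,f,g]_{\mathsf D}-\phi(\bar f;e,g)+\phi(\bar g;e,f),
\end{equation}
where in each $\phi$ the last two edges point toward their common vertex in $\mathsf D$. The four cycles $\dd[e,f,g]$ are a basis of $Z(\mathsf D)$. So we may cancel $\mathsf N$ against $\mathsf D$ by setting \eqref{eq:N} equal to zero. In what remains, $C_3\to C_2\to C_1$ is a subcomplex with acyclic quotient.

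Number the vertices of $K_4$ and let $p_{ij}$ label the edge from $i$ to $j$. For $c\in Z(K_4)$ let $c_{e,f,g}$ be the coefficient of $[e,f,g]$. An element of $Z(\mathsf D)$ is determined by its coefficients of the trees $[f,g]$, so \eqref{eq:N} gives
$$-2\,\partial c=\sum_{\{i,j,k,l\}=\{1,2,3,4\}}\ \sum_{m\in\{i,j\}}c_{ij,ik,ml}\;\phi(p_{jk};p_{kl},p_{ml}),$$
the first sum being over all orderings. Take $c$ to be the join of $[23,31]+[31,12]+[12,23]$ with $[14]-[24]$, and put $(p_{14},p_{24},p_{34},p_{31},p_{32},p_{12})=(u,v,w,u',v',t)$. The terms with $l=4$ give the first line of \eqref{eq:R}, and those with $l=3,2,1$ give the second.

Finally, the translates of this $c$ span $Z(K_4)$. Indeed, every cycle is a combination of boundaries of sets of four edges. Such a set is a square or contains exactly one triangle. So $Z(K_4)$ is spanned by the boundaries of squares and the translates of $c$, and $\dd\dd=0$, applied to five edges, expresses the former by the latter.
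\end{proof}

\section{The second homology of $\IO$}\label{sec:H2}

\subsection{A description of the cycles}
Define $\tilde C_1$, with generators $\tpsi(z;x,y)$, like $C_1$ but without the antisymmetry. The kernel $\Sigma$ of $\tilde C_1\to C_1$ is spanned by the elements
$$\sigma(z;x,y)=\tpsi(z;x,y)+\tpsi(z;y,x).$$
The rule $\phi(\ell;x,y)\mapsto\tpsi(x;\ell,-x-y)$ restricts to a lift $j\colon C_2\to\tilde C_1$ of $\partial$, given by \eqref{eq:dQ} with $\tpsi$ in place of $\psi$. For a basis $(x,y,z)$ put $Q^+(x;y,z)=Q(x;y,z)+Q(x;y,-y-z)$. Then
\begin{equation}\label{eq:Qplus}
jQ^+(x;y,z)=\tpsi(z+y;x,y)-\tpsi(z;x,y).
\end{equation}
Substitution in \eqref{eq:R} shows that $\rho(w;u,u')=jR(w;u,u')$ is equal to
\begin{equation}\label{eq:rho}
\begin{split}
&\sigma(w;u,v')+\sigma(w;v,u')-\sigma(w;u,u')-\sigma(w;v,v')\\
&+\sigma(u;u',w)+\sigma(u';u,w)-\sigma(u;t,w)+\sigma(v;v',w)+\sigma(v';v,w)-\sigma(v;t,w).
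\end{split}
\end{equation}

A \emph{splitting} is a pair $(x,\xi)\in L\times L^*$ with $\xi(x)=1$. Let $V$ be the direct sum of the planes $[x,\xi]\otimes(\ker\xi\otimes\F)$, with the convention $[-x,-\xi]=-[x,\xi]$. Define
$$\varepsilon\colon\tilde C_1\to V,\qquad\varepsilon\,\tpsi(z;x,y)=\det(x,y,z)\,[x,\xi]\otimes y.$$

\begin{lemma}\label{lem:exact}
The sequence $0\to C_2\xrightarrow{j}\tilde C_1\xrightarrow{\varepsilon}V\to0$ is exact. Consequently $H_2(\IO)$ is the quotient of $\Sigma\cap\ker\varepsilon$ by the span of the elements $\rho(w;u,u')$.
\end{lemma}

\begin{proof}
The sequence is a direct sum over splittings up to sign. Fix one, and consider the Farey tessellation of $\ker\xi$. Each Farey edge $\{\pm y,\pm z\}$ contributes the two generators $\tpsi(z;x,y)$ and $\tpsi(y;x,z)$, and $\varepsilon$ identifies their span with $A=\ker\xi\otimes\F$. The six $\phi$'s of a Farey triangle map to a basis of the three copies of $A$ on its sides. We have $\varepsilon j=0$ because the three vectors of the triangle sum to zero. Hence $j$ maps the $4$-dimensional summand of $C_2$ belonging to the triangle isomorphically onto the kernel of the sum map $A^3\to A$. Exactness follows because the incidence graph of Farey edges and triangles is a tree. The last statement now follows from Propositions~\ref{prop:even} and~\ref{prop:odd}.
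\end{proof}

\subsection{Forgetting the splittings}
Let $E$ have a generator $[x]$ for each primitive $x\in L$, with $[-x]=-[x]$. Call $x$ and $y$ \emph{adjacent} if they are part of a basis, and in that case put $\tau(x,y)=[x]+[y]-[x+y]$. Let $D\subset\bigwedge^2E$ be spanned by the $[x]\wedge[y]$ with $x,y$ adjacent, and define
$$\delta\colon D\to E\otimes\h,\qquad\delta([x]\wedge[y])=[x]\otimes y-[y]\otimes x.$$
The next proof uses the method of lowering a height function, as in Maazen's work on unimodular sequences and in \cite{CP}.

\begin{lemma}\label{lem:height}
The kernel of $\delta$ is spanned by the elements $\tau(w,u)\wedge\tau(w,u')$, where $(u,u',w)$ is a basis.
\end{lemma}

\begin{proof}
These elements lie in $\ker\delta$, and we reduce a given $c\in\ker\delta$ modulo them. Fix a surjection $h\colon L\to\Z$. Let $m$ be the largest \emph{height} $|h(x)|$ of a vector occurring in $c$, and suppose first that $m\ge2$.

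If $[x]\wedge[x']$ occurs with $h(x)=h(x')=m$, complete $x,x'$ to a basis by a vector $w$ with $-m<h(w)<0$. Using $\tau(w,x)\wedge\tau(w,x')$ we replace this term by terms that have at most one factor of height $m$. Do this for all such terms.

Now fix $x$ with $h(x)=m$. The terms containing $x$ add up to $[x]\wedge e$, where $e$ lies in the span $E_x$ of the $[y]$ adjacent to $x$ and of height less than $m$. Since $\delta c=0$, the element $e$ is in the kernel of the natural surjection $E_x\to\h$. We can replace $[x]\wedge e$ by terms of smaller height in the following two cases.
\begin{enumerate}
\item[(a)] $e=\tau(y,y')$, where $(x,y,y')$ is a basis and $y,y',y+y'$ have height less than $m$. One of $y,y',-y-y'$, say $w$, has $h(w)<0$, and we use $\tau(w,x)\wedge e$.
\item[(b)] $e=e_y-e_{y'}$, where $e_y=[y]+[x-y]$, $(x,y,y')$ is a basis, and $0<h(y),h(y')<m$. Here we use $\tau(-x,y)\wedge\tau(-x,y')$.
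\end{enumerate}
These elements span the kernel provided the quotient of $E_x$ by them has dimension at most $3$. In the Farey graph of $L/\Z x$ no two vertices with $h\equiv0\pmod m$ are adjacent. The link of every vertex is connected, so the remaining vertices span a connected graph. Thus (b) makes all the $e_y$ equal. Modulo this one element, $[y]$ depends only on the image of $y$ in $L/\Z x$. Every basis of $L/\Z x$ lifts to a pair as in (a): take $0\le h(y)<m$ and $-m<h(y')\le0$. So by the Euclidean algorithm two further elements span the quotient. Hence we can remove $x$ from $c$, and by induction we may assume $m\le1$.

Put $L_0=\ker h$ and $L_1=h^{-1}(1)$. The terms $[p]\wedge[p']$ with $p,p'\in L_1$ form a $1$-chain of primitive segments in the affine lattice $L_1$. It is a cycle because $(1\otimes h)\delta c=0$. Such a cycle is a sum of boundaries of unimodular triangles, as one sees by shortening its segments to edges of a fixed triangulation of the plane. Using the elements $\tau(-p,p')\wedge\tau(-p,p'')$ we can therefore remove these terms.

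Now $c=\sum_{p\in L_1}[p]\wedge e_p+c_0$, where $e_p$ and $c_0$ involve only $L_0$. Each $e_p$ maps to zero in $\h$, so it is a combination of elements $\tau=\tau(y,y')$ with $(y,y')$ a basis of $L_0$. Using $\tau(y,p)\wedge\tau$ and $\tau(y',p)\wedge\tau$ we can translate $p$ by $y$ or $y'$ in the term $[p]\wedge\tau$, at the cost of changing $c_0$. So we may assume $c=[p]\wedge e+c_0$ for a single $p$, and then $(1\otimes h)\delta c=0$ gives $e=0$. If $c_0\ne0$, its support is a finite subgraph of the Farey graph and so has a vertex with one or two neighbors. These neighbors are linearly independent, which contradicts $\delta c_0=0$.
\end{proof}

\subsection{Wheels}
For primitive $x$ consider the affine lattice $\mathbb A_x=\{\xi\in L^*:\xi(x)=1\}$. A basis $(x,y,z)$ determines the primitive segment from $\xi$ to $\xi'=\xi-\zeta$, and the element
$$\beta=\sigma(z+x;x,y)-\sigma(z;x,y),$$
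which we call a \emph{bar}. It is unchanged by $y\mapsto-y$ and by $z\mapsto-z-x$. From \eqref{eq:rho} we get
\begin{equation}\label{eq:square}
\rho(w;u',u)-\rho(w;u,u')=\sigma(u+t+w;t,w)-\sigma(u+t;t,w)-\sigma(u+w;t,w)+\sigma(u;t,w).
\end{equation}
So modulo the $\rho$'s a bar is also unchanged by $z\mapsto z+y$, and it depends only on $x$ and the unoriented segment. In $\rho(w;u,u')+\rho(w;u,v')$ the terms from the first line of \eqref{eq:rho} cancel, and the other twelve combine into six bars in $\mathbb A_w$. This gives the \emph{parallelogram relation}: in a lattice parallelogram of area one, the sum of the four sides equals the sum of the two diagonals.

Choose a translation-invariant triangulation of $\mathbb A_x$ by unimodular triangles. The \emph{wheel} $\omega(x,\xi)$ is the sum of the six bars in the link of $\xi$ minus the sum of the six bars incident to $\xi$. If the diagonals of the triangulation are flipped, the wheel changes by the alternating sum of the four parallelogram relations around $\xi$. Any two such triangulations are connected by flips, so modulo the $\rho$'s the wheel depends only on $(x,\xi)$.

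\begin{theorem}\label{thm:H2}
The wheels are cycles and their classes span $H_2(\IO)$. They satisfy $\omega(-x,-\xi)=-\omega(x,\xi)$ and $g\,\omega(x,\xi)=\omega(gx,g\xi)$ for all $g\in\GL_3(\Z)$.
\end{theorem}

\begin{proof}
The identities are clear from the definition. Define $\pi\colon\Sigma\to D$ by $\pi\sigma(z;x,y)=\det(x,y,z)[x]\wedge[y]$. Then $\delta\pi$ is $\varepsilon$ followed by $[x,\xi]\mapsto[x]$, and \eqref{eq:rho} gives $\pi\rho(w;u,u')=\pm\tau(w,u)\wedge\tau(w,u')$. By Lemmas~\ref{lem:exact} and~\ref{lem:height}, every class has a representative in $\ker\pi$, and $\ker\pi$ is spanned by bars.

Identify each $\ker\xi$ with $L/\Z x$, and identify this with the translation lattice of $\mathbb A_x$ by means of the form $\det(x,\cdot,\cdot)$. Then, up to a universal sign,
$$\varepsilon\beta=\big([x,\xi']-[x,\xi]\big)\otimes(\xi'-\xi).$$
Different lines $\Z x$ contribute to different summands of $V$, so we may treat one $\mathbb A_x$ at a time. (The cycles are the equilibrium stresses of a plane framework, in Maxwell's sense.) Fix a triangulation with edge vectors $v_1+v_2+v_3=0$. By the parallelogram relation and induction on distance in the Farey tree, every bar is a combination of edges of this triangulation.

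Let $T_i$ be translation by $v_i$ and let $\beta_i$ be the bar from $\xi$ to $\xi+v_i$. For Laurent polynomials $f_i$ in the translations, $\sum f_i\beta_i$ is killed by $\varepsilon$ exactly when the three products $f_i(T_i-1)$ are equal. By unique factorization this means $f_i=f\prod_{k\ne i}(T_k-1)$ for some $f$. The case $f=-1$ is $\omega(x,\xi)$.
\end{proof}

\section{Cohomology of $\Gamma_{3,s}$}\label{sec:coh}

\subsection{Representations and cohomology of $\SL_3(\Z)$}
Let $M_{a,b}$ be the part of bidegree $(a,b)$ of the ring
$$\mathcal O=\F[x,y,z,\xi,\eta,\zeta]/(x\xi+y\eta+z\zeta).$$
These are the irreducible algebraic representations of $\SL_3$. The module $\SF\lambda\h$ has the parity of $|\lambda|$, and it restricts to $M_{a,b}$ with $a=\lambda_1-\lambda_2$ and $b=\lambda_2-\lambda_3$.

We use the following result of Bajpai, Harder, Horozov and Moya Giusti \cite{BHHM}. Let $d_{a,b}$ be the dimension of the cuspidal cohomology of $\SL_3(\Z)$ in degree $2$ with coefficients in $M_{a,b}$. It is zero unless $a=b>0$. Then the dimension of $H^p(\SL_3(\Z);M_{a,b})$ is
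\begin{equation}\label{eq:BHHM}
\begin{cases}
\mathbf 1(a=b=0)&p=0,\\
\dim\mathcal S_{a+b+3}+\mathbf 1(ab=0,\ a+b\text{ odd})+d_{a,b}&p=2,\\
\dim\mathcal S_{a+2}+\dim\mathcal S_{b+2}+\mathbf 1(a,b\text{ even and positive})+d_{a,b}&p=3,\\
0&\text{otherwise,}
\end{cases}
\end{equation}
where $\mathbf 1(\cdot)$ is $1$ if the condition holds and $0$ if not. We also use the known isomorphism $H_1(\IO)\cong\Hom(\h^*,\bigwedge^2\h^*)/\h^*$; see \cite{Kawazumi}. As an $\SL_3(\Z)$-module this is $M_{2,0}$.

Let $M$ be the odd module that restricts to $M_{a,b}$. The Hochschild--Serre spectral sequence and the case $p=1$ of \eqref{eq:BHHM} give
\begin{equation}\label{eq:HS}
H^1(\Out(F_3);M)=\Hom_{\SL_3(\Z)}(M_{2,0},M),\qquad H^2(\Out(F_3);M)\hookrightarrow\Hom_{\SL_3(\Z)}(H_2(\IO),M).
\end{equation}
By Proposition~\ref{prop:odd}, a class in $H^2$ is given by a \emph{cocycle}, that is, an equivariant map $c\colon C_2\to M$ that kills \eqref{eq:R}. By the branching rule, the only vectors of $M_{a,b}$ fixed by the stabilizer $\SL_2(\Z)$ of $(x,\xi)$ are the multiples of $x^a\xi^b$. So
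$$c\big(\omega(x,\xi)\big)=\kappa(c)\,x^a\xi^b$$
for a scalar $\kappa(c)$. By Theorem~\ref{thm:H2} and \eqref{eq:HS}, \emph{the map $\kappa\colon H^2(\Out(F_3);M)\to\F$ is injective}. It is zero if $a+b$ is even, since $\omega(-x,-\xi)=-\omega(x,\xi)$. In the next two subsections we assume that $a+b$ is odd, so that $M$ is $M_{a,b}$ with its natural action of $\GL_3(\Z)$.

\subsection{A difference equation}
Fix a basis $(x,y,z)$. Let $m\mapsto\overline m$ be the homomorphism from $\mathcal O$ to $\mathcal B=\F(x,y)[z]$ that fixes $x,y,z$ and sends $(\xi,\eta,\zeta)$ to $(y,-x,0)$. Given a cocycle $c$, put $p(x,y,z)=\overline{c(Q^+(x;y,z))}$, and choose $f\in\mathcal B$ with $f(z+y)-f(z)=p$. The derivative $k_0=\partial_zf$ does not depend on the choice, and $yk_0$ is a homogeneous polynomial of degree $a+b$. Put
$$k=k_0(x,y,z)+(-1)^bk_0(y,x,z),\qquad g=xyk.$$
Thus $g$ is a homogeneous polynomial of degree $a+b+1$.

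\begin{lemma}\label{lem:diff}
The polynomial $g$ does not involve $z$. It satisfies $g(y,x)=(-1)^bg(x,y)=-g(x,-y)$ and
$$g(x,y+x)-2g(x,y)+g(x,y-x)=\kappa(c)\,x^ay^{b+1}.$$
\end{lemma}

\begin{proof}
Let $U\cong\Z^2$ be the group of maps that fix $x,y$ and add to $z$ an element of $\Z x+\Z y$. It acts on $\mathcal B$, and $m\mapsto\overline m$ is equivariant. The stabilizer in $U$ of a splitting is trivial or cyclic, and it acts unipotently on the corresponding plane in $V$. Moreover $u-1$ is surjective on $\mathcal B$ for every $u\ne1$ in $U$. By Shapiro's lemma $\mathrm{Ext}^1_U(V,\mathcal B)=0$. So by Lemma~\ref{lem:exact} there is a $U$-map $F\colon\tilde C_1\to\mathcal B$ with $Fj=\overline c$. It kills every $\rho$.

Let $(x',y')$ be a basis of $\Z x+\Z y$ of determinant $e=\pm1$. Then $\overline{c(Q^+(x';y',z))}=e^bp(x',y',z)$, so \eqref{eq:Qplus} gives
$$\partial_zF\big(\sigma(z;x',y')\big)=e^b\,k(x',y',z).$$
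The symmetries of $g$ follow from those of $\sigma$. By \eqref{eq:square}, a second difference of $F(\sigma(z;x,y))$ in $z$ vanishes, so $k$ is independent of $z$.

Let $(i,n)$ denote the point of $\mathbb A_x$ that vanishes on $z+ix$ and $y+nx$. Every bar from $(i,n)$ to $(i+1,n)$ has $F$-value $r_n=x\,k(x,y+nx)$. For $e=\pm1$ let $f_e(z)$ be the value of the bar from $(0,0)$ to $(0,e)$. By $U$-equivariance the bar from $(i,0)$ to $(i',e)$ has value $f_e(z+ix+e(i-i')y)$. The parallelogram relation reads
$$f_e(z+x+ey)+f_e(z-ey)-f_e(z+x)-f_e(z)=r_0+r_e.$$
Hence $f_e$ has degree at most $2$ in $z$, and $ey(x+ey)f_e''=r_0+r_e$.

Now evaluate $F$ on the wheel at $(0,0)$ with edge directions $(1,0),(0,1),(1,1)$. The horizontal bars give $r_1+r_{-1}-2r_0$. The four bars between rows $0$ and $e$ give
$$f_e(z+ex)+f_e(z-ex-y)-f_e(z-y)-f_e(z)=x(x+ey)f_e''=\frac{ex}{y}(r_0+r_e).$$
The total is $\kappa(c)x^ay^b$. Multiplying by $y$ gives $(y+x)r_1-2yr_0+(y-x)r_{-1}=\kappa(c)x^ay^{b+1}$, which is the stated equation.
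\end{proof}

\begin{lemma}\label{lem:four}
If $\kappa(c)\ne0$ then $(a,b)$ is $(3,0)$, $(5,0)$, $(4,1)$ or $(3,2)$. In the first two cases $k$ is a nonzero multiple of $x^2+y^2$ and of $x^2y^2$ respectively.
\end{lemma}

\begin{proof}
Assume $\kappa(c)=1$, and put $q=b+1$ and $m=\lfloor q/2\rfloor$. Use the expansion $D^2/(e^D-2+e^{-D})=\sum(1-2i)B_{2i}D^{2i}/(2i)!$, where the $B_{2i}$ are Bernoulli numbers. Lemma~\ref{lem:diff} gives
$$g(1,y)=\sum_{i=0}^{m+1}g_i\,y^{q+2-2i},\qquad g_i=\frac{(1-2i)B_{2i}\;q!}{(2i)!\,(q+2-2i)!}\ne0\quad(i\le m).$$
Reversing the list of nonzero coefficients multiplies it by $(-1)^b$. If $q=1$, this forces $6g$ to be $xy^3+x^3y$ or $x^3y^3$, which gives the first two cases.

Let $q\ge2$. If $g_{m+1}=0$ then $(-1)^bg_m=g_0=1/((q+1)(q+2))$. Otherwise $(-1)^bg_m=g_1=-1/12$. Now $g_m$ is $(1-q)B_q/2$ for even $q$ and $q(2-q)B_{q-1}/6$ for odd $q$. For $q=2,\dots,6$ the values of $(-1)^bg_m$ are
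$$\tfrac1{12},\quad-\tfrac1{12},\quad-\tfrac1{20},\quad\tfrac1{12},\quad\tfrac5{84}.$$
For $q\ge7$ we have $|g_m|>1/12$, because $|B_{2i}|\ge1/42$ with equality only for $i=3$. So either $q=2$ and $g_{m+1}=0$, or $q=3$ and $g_{m+1}\ne0$. In both cases the symmetry forces $\deg g=6$.
\end{proof}

\subsection{The four remaining cases}

\begin{proposition}\label{prop:H2}
For the odd module $M$ restricting to $M_{a,b}$, the space $H^2(\Out(F_3);M)$ has dimension $1$ if $(a,b)$ is $(4,1)$ or $(3,2)$, and is zero otherwise.
\end{proposition}

\begin{proof}
First we exclude $(3,0)$ and $(5,0)$. Here $p=c(Q^+(x;y,z))$ is a polynomial that is even in $x$, odd in the pair $(y,z)$, and invariant under $z\mapsto-y-z$. In particular it is divisible by $y$. So the solution of $f(z+y)-f(z)=p$ with $f(0)=0$ is a polynomial, odd in $z$ and even in $x$ and $y$. It defines an equivariant map $f\colon\tilde C_1\to M$ with $f(\sigma(z;x,y))=zk(x,y)$.

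The cochain $A=c-fj$ kills $Q^+$. By \eqref{eq:Qrel}, $A(Q(\ell;x,y))$ is then alternating in $x,y,-x-y$, and so it is divisible by their Vandermonde determinant. Its value $A_\ell$ at $(x,y)=(1,-1)$ is therefore an even polynomial in $\ell$ of degree at most $a-3$. Evaluate the identity $A(R)+f(\rho)=0$ at $(w,u,u')=(-1,1,1)$, $(-1,1,0)$ and $(-2,1,1)$. This gives
\begin{gather*}
2A_0-3A_1=3k(0,1)-3k(1,1),\qquad 4A_1-2A_0=2k(1,1)-4k(0,1),\\ A_2=2k(1,2)-k(0,2).
\end{gather*}
For $k=x^2+y^2$ we get $(A_0,A_1)=(-6,-3)$, whereas $A_\ell$ is constant. For $k=x^2y^2$ we get $(A_0,A_1,A_2)=(-3,-1,8)$, whereas $A_2=4A_1-3A_0$. So $\kappa(c)=0$ in both cases.

It remains to construct two cocycles. Put $X=x\xi$ and $Y=y\eta$, and let
$$f_1=z(x^2-y^2)(X-Y),\quad f_2=\zeta x^2y^2,\quad f_3=z(X^2-XY+Y^2),\quad f_4=\zeta(Xy^2+Yx^2).$$
For $i\le4$ let $c_i$ be $j$ followed by the equivariant map $\tpsi(z;x,y)\mapsto f_i/2$. Then $c_i(R)$ is obtained by putting $f_i$ for $\sigma$ in \eqref{eq:rho}. Define also
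$$c_5\big(Q(z;x,y)\big)=z^2\big((x-y)(\xi^2-\eta^2)+(x+y)\xi\eta\big).$$
This respects \eqref{eq:Qrel} because it is symmetric in $x$ and $y$.

Each $c_i(R(w;u,u'))$ is symmetric in $u,u'$. For $i\le4$ this follows from \eqref{eq:square}, since $\zeta f_i$ is the sum of a polynomial in $x,y,\xi,\zeta$ and a polynomial in $x,y,\eta,\zeta$. For $i=5$ it follows from \eqref{eq:Qplus} and \eqref{eq:square}, since
$$c_5\big(Q^+(x;y,z)\big)=x^2y(3\eta^2-3\eta\zeta-\zeta^2)$$
is invariant under $z\mapsto z+x$.

Let $(\alpha,\alpha',\gamma)$ be dual to $(u,u',w)$. By homogeneity we may set $w=-2$, $u=1+r$, $u'=1+r'$, and then $\gamma=(\alpha u+\alpha'u')/2$. The other bases that occur in \eqref{eq:R} and \eqref{eq:rho} have the following duals:
\begin{gather*}
(v,u',w):(-\alpha,\alpha',\gamma-\alpha),\qquad(u,v',w):(\alpha,-\alpha',\gamma-\alpha'),\qquad(u,t,w):(\alpha+\alpha',\alpha',\gamma),\\
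(v,v',w):(-\alpha,-\alpha',\gamma-\alpha-\alpha'),\qquad(v,t,w):(-\alpha-\alpha',\alpha',\gamma-\alpha-\alpha').
\end{gather*}
Substitution gives these values.
$$
\begin{array}{c|c|c}
&(\alpha,\alpha')=(1,0)&(\alpha,\alpha')=(1,-1)\\\hline
c_1(R)&24r'(r^2-1)&\\
c_2(R)&-12r'(r^2-1)&\\
c_3(R)&6+6r^2+12rr'&12+12rr'\\
c_4(R)&-2+2r^2-16rr'&-12+10(r^2+r'^2)-24rr'\\
c_5(R)&6+14r^2-12rr'&-4+20(r^2+r'^2)-28rr'
\end{array}
$$
So $c_1+2c_2$ and $c_5-\frac53c_3-2c_4$ vanish on $R$ at the listed points, and by symmetry also at $(0,1)$. Their values on $R$ are respectively linear and quadratic forms in $(\alpha,\alpha')$, so both are cocycles. They take values in $M_{4,1}$ and $M_{3,2}$, and their polynomials $g$ are $2x^2y^2(x^2-y^2)$ and $3x^5y-5x^3y^3+3xy^5$. By Lemma~\ref{lem:diff} they have $\kappa=-24$ and $\kappa=60$.
\end{proof}

\subsection{Cohomology calculations}
For $m=1,2,3,4,6$ let $\chi_m$ be the trace on $M_{a,b}$ of a rotation of order $m$. Explicitly, $\chi_m=e_ae_b-e_{a-1}e_{b-1}$, where $e_{-1}=0$ and
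$$\sum_{i\ge0}e_iT^i=\frac1{(1-T)(1-2\cos(2\pi/m)T+T^2)}.$$

\begin{theorem}\label{thm:main}
For all $i$ and $s$ there is an isomorphism of $\SG_s$-modules
$$H^i(\Gamma_{3,s})\cong\bigoplus_{\lambda}\big(P_{\lambda'}\circ P_{(s-|\lambda|)}\big)^{\oplus h^{i-|\lambda|}(\lambda)},$$
where $\lambda$ runs over the partitions with at most three parts and $|\lambda|\le s$. With $a=\lambda_1-\lambda_2$ and $b=\lambda_2-\lambda_3$, the numbers $h^p(\lambda)=\dim H^p(\Out(F_3);\SF\lambda\h)$ are as follows. If $|\lambda|$ is even they are given by \eqref{eq:BHHM}. If $|\lambda|$ is odd they vanish for $p\ne1,2,3$, and
\begin{gather*}
h^1(\lambda)=\mathbf 1\big((a,b)=(2,0)\big),\qquad h^2(\lambda)=\mathbf 1\big((a,b)=(4,1)\text{ or }(3,2)\big),\\
h^3(\lambda)=\frac{\chi_1+5\chi_2-4\chi_3-6\chi_4+4\chi_6}{24}-h^1(\lambda)+h^2(\lambda).
\end{gather*}
\end{theorem}

\begin{proof}
The even case is Proposition~\ref{prop:even}. In the odd case $h^1$ and $h^2$ are given by \eqref{eq:HS} and Proposition~\ref{prop:H2}, so we need only the Euler characteristic. Each $C_p$ is induced from a finite subgroup of $\SL_3(\Z)$.
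\begin{itemize}
\item For $C_1$ the subgroup is the rotation group of a cube. The map $\psi(z;x,y)\mapsto\det(x,y,z)xy$ identifies its representation with the span of $xy,yz,zx$.
\item For $C_2$ it is dihedral of order $12$. By the proof of Lemma~\ref{lem:exact} the character is $4,-4,1,-1$ on the rotations of order $1,2,3,6$ about $\ell$, and is zero elsewhere.
\item For $C_3$ it is $\Aut(K_4)=\SG_4$. By the Hopf trace formula the character of $Z(K_4)$ is $6$ at the identity, $-2$ on double transpositions, and zero elsewhere.
\end{itemize}
By Frobenius reciprocity the cochain groups in degrees $1,2,3$ have dimensions
$$\frac{\chi_1+\chi_2-2\chi_4}{8},\qquad\frac{2\chi_1-2\chi_2+\chi_3-\chi_6}{6},\qquad\frac{\chi_1-\chi_2}{4}.$$
Their alternating sum gives the formula for $h^3$.

By \eqref{eq:fibre} it remains to show that the spectral sequence
\begin{equation}\label{eq:LS}
E_2^{p,q}=H^p\big(\Out(F_3);H^q(F_3^{\,s})\big)\Longrightarrow H^{p+q}(\Gamma_{3,s})
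\end{equation}
degenerates. Since $H^2(\Out(F_3);\h^*)=0$, the identity element of $H^1(F_3;\h^*)$ extends to a class in $H^1(\Aut(F_3);\h^*)$. (Kawazumi \cite{Kawazumi} constructed such a class in every rank.) Let $\varkappa_i$ be its pullback to $\Gamma_{3,s}$ under the map that remembers only the $i$th leaf. The group $E_2^{p,q}$ is the sum of the $H^p(\Out(F_3);\h^{\otimes I})$ over the sets $I$ of $q$ leaves. For a class $c$ in one of these summands, contract the coefficients of $c\cup\prod_{i\in I}\varkappa_i$. The result is a class in $H^{p+q}(\Gamma_{3,s})$ that represents $\pm c$. So all differentials vanish.
\end{proof}

\section{Gluing through rank three}\label{sec:glue}

\subsection{Eisenstein classes and other odd-dimensional classes}

\begin{theorem}\label{thm:vanish}
Suppose $X_{2,s_1}$ and $X_{1,s_2}$ are glued to form a connected graph of rank $n$ with $s'\le1$ leaves. Then the assembly map $H_*(\Gamma_{2,s_1})\otimes H_*(\Gamma_{1,s_2})\to H_*(\Gamma_{n,s'})$ is zero in odd degrees.
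\end{theorem}

\begin{proof}
First glue one pair of leaves joining the two graphs. This factors the homomorphism as
$$\Gamma_{2,s_1}\times\Gamma_{1,s_2}\longrightarrow\Gamma_{3,s}\longrightarrow\Gamma_{n,s'},$$
where $s=2r+s'$ and the second map glues $r$ pairs of leaves. Let $i$ be odd and let $c\in H^i(\Gamma_{3,s})$ be pulled back from $\Gamma_{n,s'}$. Then $c$ is invariant under the group $W=\SG_2\wr\SG_r$ that permutes and reverses the pairs, since these symmetries become inner automorphisms of $\Gamma_{n,s'}$. By a classical theorem, the permutation module of $\SG_{2r}/W$ is the sum of the $P_\nu$ with all rows of $\nu$ even \cite[VII.2]{Macdonald}. So if an irreducible $\SG_s$-module $P_\nu$ has a nonzero $W$-invariant vector, then $\nu$ has at most one odd row.

By Theorem~\ref{thm:main}, a term of \eqref{eq:LS} with $p\le2$ and $p+q$ odd involves only partitions with $\lambda_1-\lambda_2\ge3$. For these $\lambda'$ has at least three rows of length one. By the Pieri rule every constituent of $P_{\lambda'}\circ P_{(s-q)}$ has at least two such rows. These terms therefore have no $W$-invariants, and $c$ lies in filtration $p\ge3$.

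The first homomorphism above is a map of extensions covering $\Gamma_{2,1}\times\Gamma_{1,1}\to\Out(F_3)$, so it respects the filtrations. The group $\Gamma_{2,1}\times\Gamma_{1,1}=\Aut(F_2)\times\Z/2$ has virtual cohomological dimension $2$. Hence $c$ pulls back to zero.
\end{proof}

\begin{corollary}
For every $k$ the Eisenstein class $\mathcal E_k\in H_{4k+3}(\Aut(F_{2k+3}))$ is zero. The maps of \cite{CHKV} from modular forms of weight $2k+2$ to $H_{4k+3}(\Out(F_{s+2}))$, and from $\mathcal S_{2k+2}$ to $H_{4k+1}(\Out(F_{s+2}))$, are zero for all $k$ and $s$.
\end{corollary}

All of these are defined by gluings of the kind in the theorem. The first of the two maps was conjectured in \cite{CHKV} to be injective when $s=2k+2$.

\subsection{Classes in the top dimension from cusp forms}
In this subsection $\F=\C$, $r\ge2$ is even, $N=r+2$ and $n=r+3$. We construct a class for $\GL_N(\Z)$, push it forward to $\GL_n(\Z)$, and show that it survives in $\Gamma_{3,2r}$.

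Let $J\subset\SL_N(\Z)$ be the group that preserves $A_0=\Z e_1+\Z e_2$ and acts trivially on $\Z^N/A_0$. Let $U_1\cong\Z^{N-1}$ be the subgroup of $J$ that fixes $e_1$ and acts trivially on $\Z^N/\Z e_1$. The next lemma follows Harder's method of Eisenstein cohomology. Degenerate Eisenstein classes in degree $N-1$ have also been constructed by Grbac and Grobner \cite{GG}. We give a proof because we need the restriction to $J$.

\begin{lemma}\label{lem:eis}
There is a linear map $f\mapsto\theta_f$ from $\mathcal S_N$ to $H^{N-1}(\GL_N(\Z);\det)$ such that $f\mapsto\theta_f|_J$ is injective and $\theta_f|_{U_1}=0$.
\end{lemma}

\begin{proof}
Let $\mathcal X_N$ be the space of inner products of determinant $1$ on $\R^N$, and let $A\subset\Z^N$ be an oriented summand of rank $2$. Choose a positive basis of $\Z^N$ that begins with a positive basis of $A$. An inner product identifies $A\otimes\R$ conformally with $\C$ so that this basis of $A$ becomes $1,\tau$ with $\operatorname{Im}\tau>0$. Let $z_1,\dots,z_r\in\C$ be the orthogonal projections of the other basis vectors. Since $f$ has weight $r+2$, the closed form
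$$\Omega_A=f(\tau)\,d\tau\wedge dz_1\wedge\dots\wedge dz_r$$
on $\mathcal X_N$ does not depend on the basis. Let $v_A$ be the covolume of $A$. Both $\Omega_A$ and $v_A$ are invariant under the pointwise stabilizer of $A$ in $\SL_N(\R)$. For $\operatorname{Re}\nu\gg0$ put
$$\Eis(\nu)=\sum_Av_A^{-\nu}\,\Omega_A,\qquad\text{so that}\qquad d\,\Eis(\nu)=-\nu\sum_Av_A^{-\nu}\,d\log v_A\wedge\Omega_A.$$
The form $\Eis(\nu)$ transforms under $\GL_N(\Z)$ by the determinant.

We use Langlands' theorem that an Eisenstein series formed from a square-integrable automorphic form on a Levi subgroup continues meromorphically and is holomorphic on the unitary axis; see \cite[Theorem 7.2]{Arthur}. The norm of $\Omega_A$ is a constant times $|f(\tau)|(\operatorname{Im}\tau)^{N/2}v_A^{-N/2}$, and $v_A^{-N}$ is the modulus character of the parabolic subgroup of $A$. So in an invariant frame the coefficients of both series are Eisenstein series induced from a cusp form on $\GL_2$ and a constant on $\GL_r$, with $\nu=0$ on the unitary axis. Thus $\Eis(0)$ is defined and closed. Let $\theta_f$ be its class.

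Let $\mathcal U=\Hom(\R^r,\R^2)$ be the unipotent radical of $J_\R=\SL_2(\R)\ltimes\mathcal U$. Averaging over the torus $\mathcal U/(\mathcal U\cap J)$ does not change the class of a closed form in $H^*(J)$, by the Leray spectral sequence. For $\operatorname{Re}\nu\gg0$ we average $\Eis(\nu)$ one $(\mathcal U\cap J)$-orbit of summands $A$ at a time.
\begin{itemize}
\item The two orientations of $A_0$ contribute $v_{A_0}^{-\nu}\Omega$, where $\Omega=\Omega_{A_0}+\Omega_{-A_0}$.
\item Suppose $A\cap A_0=\Z\ell$ with $\ell\neq0$. Take an integral functional $\varphi$ that vanishes on $A_0$ but not on $A$. In a basis beginning with $\ell$, the maps $1+t\,\varphi(\cdot)\ell$ in $\mathcal U$ preserve $v_A$ and the $dz_i$, and they translate $\tau$ by a nonzero integer multiple of $t$. The contribution is zero because $f$ is a cusp form.
\item Suppose $A\cap A_0=0$. The contribution is a multiple of the integral of the translates of $v_A^{-\nu}\Omega_A$ over $\mathcal U/\mathcal U_A$, where $\mathcal U_A$ is the subgroup fixing $A$ pointwise. There is a copy of $\SL_2(\R)$ in $J_\R$, complementary to $\mathcal U$, that fixes $A$ pointwise. It preserves the measure on $\mathcal U/\mathcal U_A$, so the contribution is $J_\R$-invariant.
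\end{itemize}
By analytic continuation the average of $\Eis(0)$ is $\Omega+\Omega'$, with $\Omega'$ closed and $J_\R$-invariant.

Restrict to an orbit $J_\R/\mathrm{SO}(2)$, which is contractible and has coordinates $\tau,z_1,\dots,z_r$. The cohomology of its invariant forms has a spectral sequence with terms $H^p(\mathfrak{sl}_2,\mathfrak{so}_2)\otimes(\bigwedge^q\mathcal U^*)^{\SL_2}$, which vanish unless $p$ and $q$ are even. As $N-1$ is odd, $\Omega'$ has an invariant primitive on the orbit. So $\theta_f|_J=[\Omega]$. The two terms of $\Omega$ are the holomorphic and antiholomorphic Eichler--Shimura forms of $f$, so $[\Omega]\ne0$ for $f\ne0$. Finally, $U_1$ acts by integer translations of $\tau$ and the $z_i$. The integral of $\Omega$ over the corresponding torus is zero because $f$ is a cusp form.
\end{proof}

Let $\Pi=\GL_3(\Z)\ltimes\Hom(\Z^r,\Z^3)$ be the subgroup of $\GL_n(\Z)$ that preserves $\Z e_0+A_0\subset\Z e_0\oplus\Z^N$ and acts trivially on the quotient. The next argument is a geometric form of the compatibility between product and coproduct in the Hopf algebras of Ash, Miller and Patzt \cite{AMP} and of Brown, Chan, Galatius and Payne \cite{BCGP}.

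\begin{lemma}\label{lem:gysin}
There is a linear map $f\mapsto\Xi_f$ from $\mathcal S_N$ to $H^{2n-3}(\GL_n(\Z))$ such that $f\mapsto\Xi_f|_\Pi$ is injective.
\end{lemma}

\begin{proof}
For each decomposition $\Z^n=\Z v\oplus B$ consider the submanifold of $\mathcal X_n$ on which $v\perp B$. These submanifolds have codimension $N$. They form a locally finite family, since on a compact set the length of $v$ and the covolume of $B$ are bounded. They are permuted transitively, with stabilizer $\{\pm1\}\times\GL(B)$. As $N$ is even, this group acts on the normal orientation by the determinant on $B$. So the Gysin map takes $\theta_f$ to a class $\Xi_f\in H^{2N-1}(\GL_n(\Z))$, and $2N-1=2n-3$. Its value on a transverse cycle is the integral of $\theta_f$ over the intersection with the family.

Let $f\ne0$. By Lemma~\ref{lem:eis} and Thom's theorem there are a torsion-free subgroup $J'\subset J$ of finite index and a closed oriented $(N-1)$-manifold $Y\to J'\backslash\mathcal X_N$ with $\langle\theta_f,Y\rangle\ne0$. We may take $Y$ transverse to the analogous family in $\mathcal X_N$. That family has codimension $N-1$, so it meets $Y$ in finitely many points. Let $\tilde Y$ be the $N$-torus bundle over $Y$ formed, up to scale, by the inner products
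$$q(te_0+y)=\epsilon\,(t+\varphi(y))^2+q'(y),\qquad q'\in Y,\quad\varphi\in\Hom(\Z^N,\R)/\Hom(\Z^N,\Z).$$
It is a cycle for the subgroup $J'\ltimes\Hom(\Z^N,\Z)$ of $\Pi$. For small $\epsilon>0$ the vector $e_0$ is a shortest lattice vector for each $q$. So in any orthogonal decomposition $\Z v\oplus B$ it lies in one of the two summands.

The decompositions with $v=\pm e_0$ cut out the zero section $\varphi=0$ transversely, and they contribute $\pm\langle\theta_f,Y\rangle$. Suppose $e_0\in B$, and write $\bar v,\bar B$ for the images in $\Z^N$. Then $v\perp B$ means that $\bar v\perp\bar B$ for $q'$ and that $\varphi(\bar v)$ is the integer determined by $v$. These conditions cut out, transversely, finitely many tori $\Hom(\bar B,\R/\Z)$. In $\GL(B)$ each of them is the torus of a conjugate of $U_1$, so it contributes zero. Hence $\langle\Xi_f,\tilde Y\rangle\ne0$.
\end{proof}

\begin{theorem}\label{thm:vcd}
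Let $n\ge5$ be odd, and let $\Gamma_{3,2n-6}\to\Out(F_n)$ be given by gluing the leaves in pairs. Then the composition
$$\mathcal S_{n-1}\xrightarrow{\ \Xi\ }H^{2n-3}\big(\GL_n(\Z)\big)\longrightarrow H^{2n-3}\big(\Out(F_n)\big)\longrightarrow H^{2n-3}(\Gamma_{3,2n-6})$$
is injective. In particular, the image of the assembly map $H_{2n-3}(\Gamma_{3,2n-6})\to H_{2n-3}(\Out(F_n))$ has dimension at least $\dim\mathcal S_{n-1}$.
\end{theorem}

\begin{proof}
The action on the homology of the glued graph gives a map of extensions $\Gamma_{3,2r}\to\Pi$ covering $\Out(F_3)\to\GL_3(\Z)$. On the kernels it is the product of $r$ copies of the map $F_3\times F_3\to\Z^3$ that takes the difference of the abelianizations. The spectral sequence of $\Pi$ has
$$E_2^{p,q}=H^p\Big(\GL_3(\Z);{\textstyle\bigwedge^q}(\h\otimes\C^r)\Big)=\bigoplus_{|\lambda|=q}H^p\big(\GL_3(\Z);\SF\lambda\h\big)\otimes\SF{\lambda'}\C^r.$$
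These are semisimple $\GL_r(\Z)$-modules, and they vanish for $p>3$. An invariant vector requires $\lambda'=(m^r)$ with $m$ even and $m\le3$, so $q=0$ or $q=2r$.

Let $f\ne0$. The class $\Xi_f|_\Pi$ is nonzero and has degree $2r+3$. It is invariant under $\GL_r(\Z)$, which acts by inner automorphisms of $\GL_n(\Z)$. So it lies in filtration $3$ and is represented by a nonzero invariant element of $E_2^{3,2r}$. Such an element lies in the summand $H^3(\GL_3(\Z);(\bigwedge^2\h)^{\otimes r})$.

On $(\bigwedge^2\h)^{\otimes r}$ the map to $H^{2r}(F_3^{\,2r})=\h^{\otimes2r}$ is, up to sign, the tensor power of the inclusion $\bigwedge^2\h\to\h\otimes\h$. It is therefore split injective. These modules are even, so by Proposition~\ref{prop:even} our element has nonzero image in $H^3(\Out(F_3);\h^{\otimes2r})=H^{2r+3}(\Gamma_{3,2r})$.
\end{proof}

\begin{corollary}
For odd $n$, both $H^{2n-3}(\Out(F_n))$ and $H^{2n-3}(\Aut(F_n))$ have dimension at least $\dim\mathcal S_{n-1}\ge\lfloor(n-1)/12\rfloor-1$. They are nonzero for $n=13$ and for all odd $n\ge17$.
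\end{corollary}

\begin{proof}
The map $H^*(\Out(F_n))\to H^*(\Aut(F_n))$ is injective \cite{Kawazumi,CHKV}.
\end{proof}

Church, Farb and Putman conjectured that for each $i$ the groups $H^{2n-2-i}(\Aut(F_n))$ and $H^{2n-3-i}(\Out(F_n))$ eventually depend only on the parity of $n$ \cite[Conjecture 12 and the text following it]{CFP}. The corollary shows that the first statement fails for $i=1$ and the second for $i=0$.

\section{Open questions}

For even $n\ge4$, Theorem~\ref{thm:main} gives $h^2(n-3,n-3,0)=1+\dim\mathcal S_n$. Gluing the leaves of $X_{3,2n-6}$ in pairs sends the corresponding homology classes to $H_{2n-4}(\Out(F_n))$, the group that contains the Morita class.

\begin{question}
Is $\dim H_{2n-4}(\Out(F_n))\ge1+\dim\mathcal S_n$ for all even $n\ge4$?
\end{question}

\begin{question}
Do the wheels $\omega(x,\xi)$, taken up to sign, form a basis of $H_2(\IO)$?
\end{question}

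Our methods do not decide whether the classes that \cite{CHKV} assemble from pairs of cusp forms are nonzero, since those gluings pass through rank four.

\section{Tables of results}

The first table gives $\dim H^i(\Gamma_{3,s})$ for $s\le5$. The groups not shown are zero.
$$
\begin{array}{c|rrrrrr}
s&0&1&2&3&4&5\\\hline
H^0&1&1&1&1&1&1\\
H^4&0&0&1&3&6&10\\
H^6&0&0&0&2&11&41\\
H^8&0&0&0&0&0&9
\end{array}
$$
The second lists the partitions of odd size at most $7$ with their multiplicities $h^p(\lambda)$.
$$
\begin{array}{c|c|c|l}
|\lambda|&p=1&p=2&p=3\\\hline
3&&&(2,1)\\
5&(3,1,1)&&(4,1),\ (3,2)\\
7&&(5,2)&(7),\ 2(6,1),\ 2(5,2),\ (5,1,1),\ (4,3),\ (4,2,1),\ (3,3,1)
\end{array}
$$
Every multiplicity in the computer-generated list in the introduction of \cite{Conant} agrees with the last column. This includes the value $2$ for $(5,2)$, which confirms $h^2(5,2)=1$ independently. That list does not contain $(4,2,1)$ or $(3,3,1)$. For these two partitions $h^3\ge1$ already follows from the Euler characteristic and the vanishing of $h^1$, without Section~\ref{sec:H2}.

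\begin{thebibliography}{99}
\bibitem{Arthur} J. Arthur, \emph{An introduction to the trace formula}, Clay Math. Proc. 4 (2005), 1--263.
\bibitem{AMP} A. Ash, J. Miller and P. Patzt, \emph{Hopf algebras, Steinberg modules, and the unstable cohomology of $\SL_n\Z$ and $\GL_n\Z$}, arXiv:2404.13776.
\bibitem{BHHM} J. Bajpai, G. Harder, I. Horozov and M. Moya Giusti, \emph{Boundary and Eisenstein cohomology of $\SL_3(\Z)$}, Math. Ann. 377 (2020); arXiv:1812.03734.
\bibitem{Baker} O. Baker, \emph{The Jacobian map on Outer space}, thesis, Cornell University, 2011.
\bibitem{BBM} M. Bestvina, K.-U. Bux and D. Margalit, \emph{Dimension of the Torelli group for $\Out(F_n)$}, Invent. Math. 170 (2007), 1--32.
\bibitem{BCGP} F. Brown, M. Chan, S. Galatius and S. Payne, \emph{Hopf algebras in the cohomology of $\mathcal A_g$, $\GL_n(\Z)$, and $\SL_n(\Z)$}, arXiv:2405.11528.
\bibitem{CFP} T. Church, B. Farb and A. Putman, \emph{A stability conjecture for the unstable cohomology of $\SL_n\Z$, mapping class groups, and $\Aut(F_n)$}, Contemp. Math. 620 (2014); arXiv:1208.3216.
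\bibitem{CP} T. Church and A. Putman, \emph{The codimension-one cohomology of $\SL_n\Z$}, Geom. Topol. 21 (2017), 999--1032.
\bibitem{Conant} J. Conant, \emph{The Lie Lie algebra}, arXiv:1505.01192.
\bibitem{CHKV} J. Conant, A. Hatcher, M. Kassabov and K. Vogtmann, \emph{Assembling homology classes in automorphism groups of free groups}, Comment. Math. Helv. 91 (2016), 751--806.
\bibitem{CVK} J. Conant and K. Vogtmann, \emph{On a theorem of Kontsevich}, Algebr. Geom. Topol. 3 (2003), 1167--1224.
\bibitem{CV} M. Culler and K. Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. 84 (1986), 91--119.
\bibitem{GG} N. Grbac and H. Grobner, \emph{Degenerate Eisenstein cohomology of $\SL_n(\Z)$ beyond the stable range}, preprint, 2025.
\bibitem{GVW} M. Grego, T. V\'itek and T. Willwacher, \emph{The homology of $\Out(F_8)$ and $\Aut(F_7)$}, arXiv:2609.30872.
\bibitem{Kawazumi} N. Kawazumi, \emph{Cohomological aspects of Magnus expansions}, arXiv:math/0505497.
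\bibitem{KMP} A. Kupers, J. Miller and P. Patzt, work on the nonvanishing of the Morita classes, as reported in \cite{GVW}.
\bibitem{Macdonald} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford, 1995.
\bibitem{Satoh} T. Satoh, \emph{On the low dimensional cohomology groups of the IA-automorphism group of a free group of rank three}, arXiv:1607.05393.
\end{thebibliography}

\end{document}
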